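# First-price pacing equilibria with O(n log n) shortest-path computations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conitzer et al. proved that a first-price pacing equilibrium exists, is essentially unique, and can be computed in weakly polynomial time. We compute it exactly and deterministically in strongly polynomial time $O(n\log n\,(m+n\log n))$, where $n$ counts bidders and goods and $m$ counts positive values. The best previous strongly polynomial bound was $O(n^3(m+n\log n))$. Our bound also holds for linear Fisher markets, where it improves Orlin's $O(n^4\log n)$ bound from 2010 by a factor of $n$. If there are only $k$ bidders, or only $k$ goods, we obtain $O(k^2n\log^2 n)$.

## 1. Introduction

Bidder $i$ has a budget $B_i>0$ and a value $v_{ij}\ge0$ for each divisible good $j$. A *first-price pacing equilibrium* (FPPE) consists of multipliers $\alpha_i\in[0,1]$ and allocations $x_{ij}\ge 0$ such that, with $p_j=\max_i\alpha_iv_{ij}$:

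- $x_{ij}>0$ only if $\alpha_iv_{ij}=p_j$;
- $\sum_i x_{ij}\le1$, with equality if $p_j>0$;
- $\sum_jp_jx_{ij}\le B_i$, with equality if $\alpha_i<1$.

Let $n$ be the number of bidders plus goods, and $m$ the number of positive values. Inputs are rational. Time counts arithmetic operations and comparisons. A strongly polynomial algorithm must also keep all numbers of polynomial bit length.

### Previous results

Conitzer et al. [1] proved that an FPPE exists and that its multipliers are unique and maximal. They identified it with the equilibrium of a quasi-linear Fisher market, also called an Arctic auction. This gives a weakly polynomial algorithm through the Eisenberg–Gale program. The structural theory has since been extended to other mechanisms [2]. We improve the computational result.

The best strongly polynomial bounds known to us are as follows.

| Problem | Previous bound | This paper |
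|---|---|---|
| FPPE / Arctic auction | $O(n^3(m+n\log n))$, Garg, Taherijam and Vazirani [3] | $O(n\log n\,(m+n\log n))$ |
| Linear Fisher market | $O(n^4\log n)$, Orlin [4]; $O(n^4+n^2(m+n\log n)\log n)$, Végh [5] | $O(n\log n\,(m+n\log n))$ |
| Spending-constraint market with $S$ segments | $O(Sn^3+S^2(S+n\log n)\log S)$, Végh [5]; see also Wang [6] | $O(S^2\log^2S)$ |

Baldwin, Klemperer and Lock [7] reduce Arctic auctions with stepwise seller costs to the first row. There are also fast high-accuracy algorithms for convex flows [8, 9]. Their running times depend on the accuracy and the size of the input numbers, so they are not strongly polynomial.

### New results

**Theorem 1.** An exact FPPE, and an exact equilibrium of a linear Fisher market, can be computed by deterministic strongly polynomial algorithms in time

- **(a)** $O(n\log n\,(m+n\log n))$;
- **(b)** $O(k^2n\log^2n)$, where $k$ is the smaller of the number of bidders and the number of goods.

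No perturbation or nondegeneracy assumption is needed. For dense instances, (a) lowers the stated FPPE bound from $O(n^5)$ to $O(n^3\log n)$. Bound (b) is nearly linear when either side of the market is small.

Part (a) follows from a theorem about networks (Theorem 2), which also covers uncapacitated minimum-cost flow. Our bound equals Orlin's bound for that problem [10].

### Method and credit

We view the market as a convex flow problem [11, 5] and solve piecewise-linear approximations at decreasing scales $\Delta$, as in [12]. Contracting arcs with large flow and charging work to contracted nodes come from Orlin [10]. Skipping unproductive scales appears in [4, 5, 10].

Earlier scaling algorithms for markets allow order $n$ augmentations at every scale. The difficulty is that supplies depend on prices, so one price change disturbs many nodes. Our main observation (Lemma 4) is that, if supplies are rounded to the *nearest* multiple of $\Delta$, each node contributes to the total error only in proportion to its equilibrium net supply, capped at $\Delta$. This yields $O(n\log n)$ augmentations over the entire run. The second ingredient is a fast way to find the next productive scale (Section 6).

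## 2. Price networks

A *price network* is a directed graph with a root $r$, a *factor* $c_{uv}>0$ on each arc, and numbers $b_u$ and $w_u\ge0$ at each node $u\ne r$. We assume there are no loops or parallel arcs. Among parallel arcs, only one of least factor is needed.

A positive vector $\pi$ *satisfies* arc $uv$ if
$$\pi_u\le c_{uv}\pi_v .$$
The arc is *tight* if equality holds. The vector is *feasible* if $\pi_r=1$ and it satisfies all arcs. The *supply* at $u\ne r$ is
$$s_u(\pi)=b_u-w_u\pi_u .$$

For a flow $f\ge0$, let $y_u(f)$ be outflow minus inflow at $u$. A pair $(\pi,f)$ is *compatible* if $\pi$ is feasible and $f$ uses only tight arcs. It is an *equilibrium* if also $y_u(f)=s_u(\pi)$ for all $u\neq r$. Norms of node vectors always omit the root.

**Theorem 2.** A strongly connected price network with $n$ nodes, $m$ arcs and a feasible price vector has an equilibrium. One can be computed deterministically in strongly polynomial time $O(n\log n\,(m+n\log n))$.

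Sections 2–6 prove this theorem.

The factor of a path is the product of its arc factors, and its *cost* is the logarithm of that product. Logarithms occur only in the analysis: the algorithm multiplies and compares factors. Let $d(u,v)$ be the least factor of a $u$–$v$ path, with $d(u,u)=1$. Feasibility rules out cycles of negative cost.

Every feasible $\pi$ satisfies $1/d(r,u)\le\pi_u\le d(u,r)$, and $\pi_u=d(u,r)$ is feasible. Two Bellman–Ford computations therefore give, in $O(mn)$ time, a feasible vector and positive numbers $L,H$ such that
$$L<\pi_u<H\quad\text{for every feasible }\pi\text{ and every }u. \tag{1}$$

For existence, minimize $\sum_{u\ne r}(w_ue^{\xi_u}-b_u\xi_u)$ over the nonempty compact polytope given by $\xi_r=0$ and $\xi_u-\xi_v\le\log c_{uv}$. Put $\pi=e^\xi$ and let $f$ be the multipliers of the arc constraints. The KKT conditions are exactly the equilibrium conditions.

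For the analysis, fix an arbitrary equilibrium $(\pi^*,f^*)$ and put $y^*=y(f^*)$.

We use four standard tools.

1. **Shortest paths** [13]. Given a vector satisfying all arcs, Dijkstra's algorithm on the reduced factors $c_{uv}\pi_v/\pi_u\ge1$ takes $O(m+n\log n)$ time. We call this a *search*. Arcs leaving a source or entering a sink need not be satisfied, since the price of that source or sink can be adjusted.
2. **Successive shortest paths** [14]. Suppose a network has integer capacities and no negative cycle. Then $K$ unit augmentations along shortest residual source–sink paths give a minimum-cost flow of value $K$, and the path costs are nondecreasing.
3. **Maximum flow** [15]. Dinic's algorithm with dynamic trees takes $O(m\log n)$ time per blocking flow. The number of blocking flows is at most the maximum number of arcs in a simple path.
4. **Dynamic envelopes** [16]. The upper or lower envelope of $O(n)$ lines can be kept in a balanced search tree, in $O(\log^2n)$ time per insertion or deletion.

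## 3. Proximity

**Lemma 3.** Let $(\pi,f)$ be compatible and put $y=y(f)$.

**(a)** Every arc $e$ with $f_e>\|y-y^*\|_1$ is tight for $\pi^*$.

**(b)** Suppose numbers $\varepsilon_u\ge0$, for $u\ne r$, satisfy
$$\pi_u\ge\pi_u^*\ \Rightarrow\ y_u\le y_u^*+\varepsilon_u,\qquad
\pi_u\le\pi_u^*\ \Rightarrow\ y_u\ge y_u^*-\varepsilon_u .$$
Then $\|y-y^*\|_1\le2\sum_u\varepsilon_u$.

*Proof.* Put $t_u=\pi_u/\pi_u^*$. If $f_{uv}>0$, then $t_u\ge t_v$, strictly unless $uv$ is tight for $\pi^*$. If $f^*_{uv}>0$, then $t_u\le t_v$.

Let $U$ have the form $\{u:t_u\ge a\}$ or $\{u:t_u>a\}$. No $f$-flow enters $U$, and no $f^*$-flow leaves it. Hence
$$\sum_{u\in U}(y_u-y_u^*)\ \ge\sum_{e\text{ leaving }U}f_e\ \ge\ 0. \tag{2}$$

(a) The entries of $y-y^*$ sum to zero over all nodes, and either $U$ or its complement omits $r$. So the left side of (2) is at most $\|y-y^*\|_1$. An arc $uv$ that carries $f$-flow and is not tight for $\pi^*$ leaves $U=\{x:t_x\ge t_u\}$. Its flow is therefore at most $\|y-y^*\|_1$.

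(b) The set $\{t>1\}$ omits $r$. On this set the differences $y_u-y_u^*$ have nonnegative sum, and each is at most $\varepsilon_u$. Their absolute values therefore sum to at most twice the sum of the corresponding $\varepsilon_u$.

On $\{t<1\}$ the differences have nonpositive sum, by (2) applied to the complement. Each is at least $-\varepsilon_u$, so the same bound holds. Finally, a non-root node with $t_u=1$ has $|y_u-y^*_u|\le\varepsilon_u$. ∎

If $(\pi,f)$ is itself an equilibrium, we may take $\varepsilon=0$, because supplies are nonincreasing in price. This gives:

**(U)** All equilibria have the same vector $y$. An arc that carries flow in one equilibrium is tight in every equilibrium.

A *$\Delta$-equilibrium* is a compatible pair $(\pi,f)$ in which all flows are integer multiples of $\Delta$ and
$$|y_u(f)-s_u(\pi)|\le\Delta/2\qquad(u\ne r).$$
Define
$$\Phi(\Delta)=\sum_{u\ne r}\min\Big\{\frac{2|y^*_u|}{\Delta},\,1\Big\}<n,
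\qquad
\delta=\min_{\pi\text{ feasible}}\|s(\pi)\|_\infty .$$
The algorithm computes $\delta$. It never needs to know $\Phi$.

**Lemma 4.**

**(a)** Every $\Delta$-equilibrium satisfies $\|y-y^*\|_1\le\Delta\,\Phi(\Delta)$.

**(b)** $\delta\le\|y^*\|_\infty$ and $\|y^*\|_1\le2n\delta$.

*Proof.* (a) We apply Lemma 3(b) with $\varepsilon_u=\min\{|y_u^*|,\Delta/2\}$. If $\pi_u\ge\pi^*_u$, then
$$y_u\le s_u(\pi)+\Delta/2\le y^*_u+\Delta/2 .$$
If moreover $|y^*_u|<\Delta/2$, this gives $y_u<\Delta$. Since $y_u$ is a multiple of $\Delta$, we get $y_u\le0\le y_u^*+|y^*_u|$. The case $\pi_u\le\pi^*_u$ is symmetric.

(b) The first inequality follows by taking $\pi=\pi^*$. For the second, let $\pi$ attain $\delta$. If $\pi_u\ge\pi_u^*$, then $y_u^*\ge s_u(\pi)\ge-\delta$. If $\pi_u\le\pi_u^*$, then $y^*_u\le\delta$. Apply Lemma 3(b) to $(\pi,0)$ with $\varepsilon_u=\delta$. ∎

## 4. Solving one scale

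**Lemma 5.** Let $(\pi^0,f^0)$ be compatible, with all flows integer multiples of $\Delta$. We can compute a $\Delta$-equilibrium $(\pi,f)$ using $K$ augmentations and $K+2$ searches, where
$$K\le\|y(f)-y(f^0)\|_1/\Delta .$$

*Proof.* **Thresholds.** For $u\ne r$ and real $a$, define $\theta_u(a)$ as follows. If $w_u>0$, it is the point of $[L,H]$ nearest to $(b_u-a)/w_u$. If $w_u=0$, it is $H$ when $b_u>a$ and $L$ otherwise.

The function $\theta_u$ is nonincreasing. By (1), every feasible $\pi$ satisfies
$$\pi_u\ge\theta_u(a)\Rightarrow s_u(\pi)\le a,\qquad
\pi_u\le\theta_u(a)\Rightarrow s_u(\pi)\ge a. \tag{3}$$
For integer $i$, put $\tau_u(i)=\theta_u\big(y_u(f^0)+(i-\tfrac12)\Delta\big)$.

**An auxiliary network.** The network $R$ has two kinds of arcs.

- *Real arcs.* Each arc $uv$ gives a forward arc of factor $c_{uv}$ and infinite capacity. If $f^0_{uv}>0$, it also gives a backward arc $vu$ of factor $1/c_{uv}$ and capacity $f^0_{uv}/\Delta$.
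- *Virtual arcs.* Each $u\neq r$ has a unit-capacity arc $ru$ of factor $1/\tau_u(i)$ for every $i\ge1$. It also has a unit-capacity arc $ur$ of factor $\tau_u(i)$ for every $i\le0$.

The vector $\pi^0$ satisfies all real arcs. It violates only finitely many virtual arcs, because $\tau_u(i)=L$ for large $i$ and $\tau_u(i)=H$ for very negative $i$.

We use parallel virtual arcs in the orders $1,2,\dots$ and $0,-1,\dots$, which are cheapest first. Only the first unused and last used arc of each bundle need to be represented. Thus each search sees $O(m+n)$ arcs.

**Augmentation.** Split $r$ into a source $r^+$, which takes its outgoing arcs, and a sink $r^-$, which takes its incoming arcs. Every cycle now consists of real arcs, so none is negative. Augment one unit at a time along a shortest residual $r^+$–$r^-$ path, as long as that path has negative cost.

These searches ignore residual arcs entering $r^+$ or leaving $r^-$. The first uses $\pi^0$ to reduce factors. Each later one uses the reciprocals of the previous distances from $r^+$, as usual. All nodes are reachable through virtual arcs.

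Let $g$ be the flow after $K\ge1$ augmentations. It is strictly cheaper than every flow of value $K-1$. Consequently, every $r^+$–$r^-$ path in the support of $g$ has negative cost, since otherwise we could remove it. This has two consequences.

First, decompose $g$ into $K$ unit paths and some cycles. Each path contains an arc violated by $\pi^0$, which must be a virtual arc of unit capacity. So the process terminates, and $K$ is at most the number of used virtual arcs.

Second, no node $u$ has used virtual arcs in both directions. Two such arcs would form a path of factor $\tau_u(i')/\tau_u(i)\ge1$, where $i'\le0<i$.

Let $z_u$ be the number of used virtual arcs entering $u$ minus the number leaving it. We have shown $K\le\|z\|_1$, which also holds if $K=0$. At termination, set
$$f_e=f_e^0+\Delta\,(g_{e,\mathrm{forward}}-g_{e,\mathrm{backward}}).$$
Then $f\ge0$ consists of multiples of $\Delta$, and flow conservation gives $y_u(f)=y_u(f^0)+\Delta z_u$. This proves the bound on $K$.

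**Prices.** The final $g$ has minimum cost among flows of all values. After identifying $r^+$ and $r^-$, it is therefore a minimum-cost circulation in $R$, and its residual network has no negative cycle. One more search computes the least factor $D_u$ of a residual path from $r$ to $u$. The vector $\pi_u=1/D_u$ satisfies every residual arc and has $\pi_r=1$.

Forward arcs are always residual, so $\pi$ is feasible. If $f_{uv}>0$, an arc $vu$ of factor $1/c_{uv}$ is also residual, so $uv$ is tight. The residual virtual arcs give
$$\tau_u(z_u+1)\le\pi_u\le\tau_u(z_u).$$
By (3), $|s_u(\pi)-y_u(f)|\le\Delta/2$. ∎

## 5. The algorithm

### Contraction

Suppose an arc is known to be tight for $\pi^*$. Write its equation as $\pi_z=\rho\pi_x$, naming the ends so that $z\ne r$. We *contract* the arc by substituting this equation:

- If $x\ne r$, replace $(b_x,w_x)$ by $(b_x+b_z,\ w_x+\rho w_z)$.
- Replace each arc $zv$ of factor $c$ by $xv$ of factor $c/\rho$. Replace each arc $uz$ of factor $c$ by $ux$ of factor $c\rho$.
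- Delete loops. Their factors are at least 1, because $\pi^*$ satisfies them.
- Among parallel arcs, keep one of least factor and move all their flow onto it. In a compatible pair, only arcs of least factor carry flow.

The merged node counts as a *new* node, and it is the root if $x$ was. At most $2n-1$ nodes ever exist. The symbol $n$ continues to denote the original number of nodes.

Feasible vectors of the new network correspond to feasible vectors of the old one for which the arc is tight. In particular, (1) remains true. A compatible pair for which the arc is tight maps to a compatible pair. Net outflows and supplies add under this map.

Thus $(\pi^*,f^*)$ maps to an equilibrium, for which we keep the same notation. The value $y_u^*$ is constant throughout the life of a node $u$, and contraction does not increase $\|y-y^*\|_1$. The quantities $d$, $\delta$ and $\Phi$ always refer to the current network.

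### Main loop

Start with a feasible $\pi$, with $f=0$ and with $\Delta=\infty$. Repeat the following *phase*.

1. Compute $\delta$. If $\delta=0$, leave the loop. This includes the case where only the root remains.
2. If $n\delta<\Delta/2$, *restart*: set $\Delta\leftarrow n\delta$ and $f\leftarrow0$. Otherwise set $\Delta\leftarrow\Delta/2$.
3. Replace $(\pi,f)$ by a $\Delta$-equilibrium, using Lemma 5.
4. While some arc has $f_e\ge n\Delta$, contract it.

After step 3, Lemma 4(a) gives $\|y-y^*\|_1<n\Delta$, and this persists during step 4. By Lemma 3(a), every contracted arc is tight for $\pi^*$. It is also tight for $\pi$, since it carries flow. So the contractions are valid, and the hypothesis of Lemma 5 holds in the next phase.

Let $\Delta_t$ and $\Phi_t$ denote the scale and $\Phi(\Delta_t)$ at step 3 of phase $t$.

**Lemma 6.** The number of phases, the sum $\sum_t\Phi_t$, and the total number of augmentations are all $O(n\log n)$.

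*Proof.* Fix a non-root node $u$, and consider $q_t=|y^*_u|/\Delta_t$ over the phases in which $u$ is present at step 3. Step 2 ensures $q_{t+1}\ge2q_t$.

Suppose $u$ survives step 4. It has at most $n-1$ arcs in each direction, each carrying less than $n\Delta_t$. Hence
$$|y_u^*|\le|y_u|+n\Delta_t\le n^2\Delta_t .$$
So $q_t\le n^2$ in every phase of its life except possibly the last. It follows that $q_t\ge1/n$ in only $O(\log n)$ phases. It also follows that $\sum_t\min\{2q_t,1\}=O(\log n)$, because the terms below 1 have sum at most 2. Summing over all nodes gives $\sum_t\Phi_t=O(n\log n)$.

Step 2 also ensures $\Delta_t\le n\delta$, and $\delta\le\|y^*\|_\infty$ by Lemma 4(b). So in every phase some node has $q_t\ge1/n$. There are therefore $O(n\log n)$ phases.

Let $K_t$ be the number of augmentations in phase $t$. In a restart phase, which the first phase always is, Lemmas 4 and 5 give
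$$K_t\le\frac{\|y^*\|_1+\Delta_t\Phi_t}{\Delta_t}\le2+\Phi_t .$$
In any other phase, the triangle inequality through $y^*$ gives
$$K_t\le\frac{\Delta_{t-1}\Phi_{t-1}+\Delta_t\Phi_t}{\Delta_t}=2\Phi_{t-1}+\Phi_t .$$
Summing proves the last claim. ∎

### Recovering the equilibrium

When $\delta=0$, take a feasible $\pi$ with $s(\pi)=0$. Lemma 7 below finds one with a single search. Then $(\pi,0)$ is an equilibrium of the final network. By (U), $y^*=0$ there, and every arc used by $f^*$ is tight for $\pi$.

Undo the substitutions to extend $\pi$ to the original network. We claim that $(\pi,f^*)$ is an equilibrium of that network.

An original arc used by $f^*$ either became a loop of factor 1 or is represented by a final arc used by $f^*$. In both cases it is tight for $\pi$.

Now let $u\ne r$ be an original node with $w_u>0$, contained in the final node $X$. Either $X$ is the root, or $w_X>0$ and $s_X(\pi)=0=s_X(\pi^*)$. In both cases $\pi_X=\pi^*_X$, and hence $\pi_u=\pi_u^*$. So all original supplies agree under $\pi$ and $\pi^*$, which proves the claim.

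A flow on the $\pi$-tight arcs with net outflows $s_u(\pi)$ therefore exists, with the root taking the balance. One maximum-flow computation finds such a flow in $O(mn\log n)$ time.

## 6. Maintaining δ

Call the root and the nodes with $w_u>0$ *terminals*. For $\eta\ge0$, put
$$\mathrm{lo}_u(\eta)=\frac{b_u-\eta}{w_u},\qquad \mathrm{hi}_u(\eta)=\frac{b_u+\eta}{w_u}$$
at non-root terminals, and $\mathrm{lo}_r=\mathrm{hi}_r=1$. Let $\beta$ be the largest $|b_u|$ over non-terminals, or 0 if there are none.

**Lemma 7.** We have $\delta\le\eta$ if and only if $\eta\ge\beta$ and
$$\mathrm{lo}_u(\eta)\le d(u,v)\,\mathrm{hi}_v(\eta)\quad\text{for all terminals }u,v. \tag{4}$$
In that case, one search finds a feasible $\pi$ with $\|s(\pi)\|_\infty\le\eta$.

*Proof.* For feasible $\pi$, the condition $\|s(\pi)\|_\infty\le\eta$ says that $\eta\ge\beta$ and that $\mathrm{lo}_u(\eta)\le\pi_u\le\mathrm{hi}_u(\eta)$ at all terminals. Since $\pi_u\le d(u,v)\pi_v$, it implies (4).

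Conversely, (4) with $u=r$ shows that every $\mathrm{hi}_v(\eta)$ is positive. Set
$$\pi_x=\min_{v\text{ terminal}}d(x,v)\,\mathrm{hi}_v(\eta).$$
This vector satisfies all arcs and all the terminal bounds, including $\pi_r=1$. It is computed by one search towards an added sink. ∎

Recomputing all distances after every contraction would be too slow. Instead we assign each path to its most recently created node, an idea from dynamic shortest paths (see [17]).

When a node $Z$ is created, initially or by a single contraction, run two searches to obtain all distances to and from $Z$. Record them as $d_Z(u,Z)$ and $d_Z(Z,u)$, and never update them. For each terminal $u$ present at that time, store at $Z$ the constraints
$$\frac{\mathrm{lo}_u(\eta)}{d_Z(u,Z)}\ \le\ q\ \le\ d_Z(Z,u)\,\mathrm{hi}_u(\eta) \tag{5}$$
in the two variables $(q,\eta)$. When a node disappears in a contraction, discard its system and delete its constraints from all other systems.

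Let $\delta_Z$ be the least $\eta\ge0$ at which the remaining system of $Z$ has a solution $q$. Increasing $\eta$ only relaxes the system.

**Lemma 8.** At all times, $\delta=\max\{\beta,\max_Z\delta_Z\}$, where $Z$ ranges over the current nodes.

*Proof.* Let $\eta$ be the right side, and let $\pi$ attain $\delta$. The vector $\pi$ extends to a feasible vector of every earlier network, with the same prices at surviving nodes. So $(\pi_Z,\delta)$ satisfies all remaining constraints at $Z$. Together with $\beta\le\delta$, this gives $\eta\le\delta$.

For the converse, take current terminals $u,v$ and a shortest $u$–$v$ path. Let $Z$ be a most recently created node on this path. All nodes of the path were present when $Z$ was created, and arcs between surviving nodes never change. Hence
$$d_Z(u,Z)\,d_Z(Z,v)\le d(u,v),$$
and the constraints of $u$ and $v$ are still stored at $Z$. Since $\eta\ge\delta_Z$,
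$$\mathrm{lo}_u(\eta)\le d_Z(u,Z)\,d_Z(Z,v)\,\mathrm{hi}_v(\eta).$$
The case $u=r$ shows that $\mathrm{hi}_v(\eta)>0$. The two inequalities then imply (4), so $\delta\le\eta$. ∎

For each $Z$, maintain the upper envelope of the left sides of (5) and the lower envelope of the right sides. The first is nonincreasing in $\eta$ and the second is nondecreasing. Binary search over their breakpoints therefore finds $\delta_Z$ in $O(\log^2n)$ time.

There are $O(n)$ systems, each with $O(n)$ updates and queries. Maintaining $\delta$ thus costs $O(n)$ searches and $O(n^2\log^2n)$ further time in total.

**Proof of Theorem 2.** Correctness was shown in Section 5. The algorithm performs $O(n\log n)$ searches. Initialization and contractions take $O(mn)$ time, the envelopes take $O(n^2\log^2n)$, and the final flow takes $O(mn\log n)$. The total is $O(n\log n\,(m+n\log n))$.

It remains to bound bit lengths. Within a contracted node, each price ratio is a product of at most $n-1$ input factors or their inverses, taken along the forest of contracted arcs. So all current $c$, $b$, $w$ and all distances have polynomial length. The same holds for the envelope breakpoints and for $\delta$, which solve single linear equations in these data.

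Each scale equals $n\delta/2^j$ for a current or earlier $\delta$ and some $j=O(n\log n)$. Flows arise by adding and subtracting polynomially many scales. Scales, flows and the thresholds used therefore have polynomial length. Each computed price is a product of $O(n)$ of the numbers above or their inverses. The final maximum-flow computation only adds and subtracts. ∎

## 7. Markets

**Guard arcs.** Suppose a price network has an equilibrium whose non-root prices lie strictly between known positive numbers $\ell$ and $h$. For each $u\ne r$, add an arc $ru$ of factor $1/\ell$ and an arc $ur$ of factor $h$. The network becomes strongly connected, and the given equilibrium remains an equilibrium with the new arcs slack. By (U), no equilibrium sends flow on them. So Theorem 2 computes an equilibrium of the original network.

**Proof of Theorem 1(a).** Remove goods that nobody values, giving them price 0. Remove bidders who value nothing, giving them multiplier 1. Let $v_{\min}$ and $v_{\max}$ be the smallest and largest positive values. Build the following network:

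- Bidder $i$ has $(b_i,w_i)=(B_i,0)$.
- Good $j$ has $(b_j,w_j)=(0,1)$.
- Each positive $v_{ij}$ gives an arc $ij$ of factor $1/v_{ij}$.
- Each bidder has an arc $ir$ of factor 1.

Put $\alpha_i=\pi_i$, $p_j=\pi_j$ and $x_{ij}=f_{ij}/p_j$, and read $f_{ir}$ as unspent budget. Feasibility says that $\alpha_i\le1$ and $\alpha_iv_{ij}\le p_j$. The supply equations say that each good is sold completely and each budget is split into spent and unspent money. Compatibility says that winners bid exactly $p_j$ and that bidders with unspent money have $\alpha_i=1$. So network equilibria are exactly the FPPE with positive multipliers and prices.

An FPPE exists by [1, Theorem 1]. A bidder with $\alpha_i<1$ spends $B_i\le\alpha_i\sum_jv_{ij}$. Hence
$$\min\Big\{1,\frac{B_i}{\sum_jv_{ij}}\Big\}\le\alpha_i\le1,\qquad v_{\min}\min_i\alpha_i\le p_j\le v_{\max}.$$
These bounds supply $\ell$ and $h$, and Theorem 2 applies.

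In a linear Fisher market, each buyer values some good and spends her whole budget on goods minimizing $p_j/v_{ij}$, and all goods are sold. An equilibrium exists [18]. Delete the arcs $ir$. Network equilibria are then exactly Fisher equilibria, with $\pi_i=\min_jp_j/v_{ij}$. Writing $B=\sum_iB_i$, the required bounds are
$$\frac{B_i}{\sum_jv_{ij}}\le\pi_i\le\frac{B}{v_{\min}},\qquad v_{\min}\min_i\pi_i\le p_j\le B. \qquad ∎$$

**Spending constraints.** Here each of $S$ *segments* $\sigma$ joins a buyer $i$ to a good $j$, and has a value $v_\sigma>0$ and a spending cap $a_\sigma>0$. Every buyer and every good has a segment. An equilibrium consists of prices $p_j$, thresholds $\pi_i>0$ and spending $z_\sigma\in[0,a_\sigma]$. Spending sums to $B_i$ at each buyer and to $p_j$ at each good, and
$$z_\sigma>0\Rightarrow p_j\le v_\sigma\pi_i,\qquad z_\sigma<a_\sigma\Rightarrow p_j\ge v_\sigma\pi_i .$$

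**Corollary 9.** If such a market has an equilibrium, one can be computed in strongly polynomial time $O(S^2\log^2S)$.

*Proof.* Give buyer $i$ the data $(b,w)=(B_i,0)$, good $j$ the data $(\sum_{\sigma\text{ at }j}a_\sigma,\,1)$, and segment $\sigma$ the data $(-a_\sigma,0)$. Add arcs $i\sigma$ of factor $1/v_\sigma$ and $j\sigma$ of factor 1. The two notions of equilibrium correspond through
$$f_{i\sigma}=z_\sigma,\quad f_{j\sigma}=a_\sigma-z_\sigma,\quad\pi_j=p_j,\quad\pi_\sigma=\max\{p_j,v_\sigma\pi_i\}.$$

To obtain guard bounds, take an equilibrium and lower each $\pi_i$ to the largest $p_j/v_\sigma$ over the segments on which $i$ spends. This preserves the equilibrium conditions. Since $z_\sigma\le p_j\le B$, we get $B_i/\sum_{\sigma\text{ at }i}v_\sigma\le\pi_i\le B/v_{\min}$. Also $p_j\ge\min\{a_\sigma,v_\sigma\pi_i\}$ for any segment at $j$. The network has $O(S)$ nodes and arcs, so Theorem 2 gives the claim. ∎

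## 8. Few bidders or few goods

We prove Theorem 1(b) by implementing the same algorithm differently. Eliminating the larger side with heaps is an idea from unbalanced transportation algorithms [19].

In the guarded market network, call a current node a *core node* if it contains the root or a node of the smaller side. There are at most $k+1$ core nodes. Every arc has a core end, so every other node is an original node of the larger side. We call these *leaves*. A leaf has $O(k)$ arcs, all joining it to core nodes.

Start with price $\ell$ at bidders and $h$ at goods, which is feasible. Take $L=\ell/2$ and $H=2h$. During the loop we store prices only at core nodes. Flows are stored in money units, so changing $\Delta$ requires no rescaling.

**Searches.** For each ordered pair $X,Y$ of core nodes, counting $r^+$ and $r^-$ separately, keep a heap of the residual paths $X\to u\to Y$ through leaves, keyed by factor. Building these heaps takes $O(k^2n\log n)$ time. Changing one arc takes $O(k\log n)$ time.

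A search needs only the heap minima and the arcs between core nodes, so it takes $O(k^2)$ time. Expanding a shortest path and removing cycles gives a shortest simple path with $O(k)$ arcs. An augmentation therefore costs $O(k^2\log n)$.

Between phases, we update only those real arcs whose flow changed or was reset. This work is charged to the augmentations that put flow on them or changed it. A further heap of the positive flows supports restarts and step 4.

**Virtual arcs.** We cannot afford to update all virtual arcs in every phase. Call a leaf *plain* if its net outflow was zero at the start of step 3 and none of its virtual arcs has been used in this phase.

In a $\Delta$-equilibrium, Lemma 4(a) bounds the number of non-root nodes with $y_u\ne0$ by
$$\sum_{u\ne r}\min\Big\{\frac{|y_u|}{\Delta},1\Big\}\le\frac{\|y-y^*\|_1}{\Delta}+\Phi(\Delta)\le2\Phi(\Delta).$$
So at most $2\Phi_{t-1}+2K_t$ leaves are non-plain in phase $t$, where $\Phi_0=0$. We update the virtual arcs of these leaves and of the core nodes explicitly. Plain leaves are handled as follows.

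- If the leaves are bidders, a plain leaf has $\tau_u(0)=H$. Its value $\tau_u(1)$ changes only once, when $\Delta/2$ falls below its budget. Sorting the budgets identifies these changes.
- If the leaves are goods, all plain leaves have the same virtual factors. Keep their virtual arcs out of the pair heaps. Instead, for each core node, keep one heap of its residual real arcs to plain leaves and one of those from plain leaves. Their minima give the best two-arc paths that use one such virtual arc. A path using two has nonnegative cost and is irrelevant.

Changing a leaf's status costs $O(k\log n)$. By Lemma 6, all work described so far takes $O(k^2n\log^2n)$ time.

**Contractions.** When a leaf is merged with a core node, keep the core node's price variable. This deletes $O(k^2)$ heap entries and changes $O(k)$ arcs between core nodes. Two core nodes are merged at most $k$ times, and each such merge changes $O(n)$ arcs. The total is $O(k^2n\log n)$.

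**Computing $\delta$.** We replace the envelopes by a table of the distances $d$ between core nodes. A second set of pair heaps, for the arcs of the price network itself, supports searches in $O(k^2)$ time. Initializing the table takes $O(k^3)$ time. After a contraction creates $Z$, search to and from $Z$ and set
$$d(X,Y)\leftarrow\min\{d(X,Y),\ d(X,Z)\,d(Z,Y)\}$$
for the other core nodes. This is correct because contraction does not increase their distances, and every new path passes through $Z$.

Now apply Lemma 7. Leaves that are bidders contribute only their largest budget, through $\beta$. Leaves that are goods have $\mathrm{lo}=-\eta$ and $\mathrm{hi}=\eta$. The inequalities (4) with such a leaf as $u$ are then redundant, because those with $u=r$ already make all $\mathrm{hi}_v$ positive.

For a core terminal $u$, only the nearest such leaf $v$ matters. We find it from the table and, for each core node, a heap of its arcs to leaves. Thus $\delta$ is determined by $O(k^2)$ inequalities in one variable, which take $O(k^2)$ time to form and solve.

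**Recovery.** One ordinary search gives the final prices. Every simple path in the final maximum-flow network has $O(k)$ arcs, so that computation takes $O(km\log n)=O(k^2n\log n)$ time. The bit-length bounds are unchanged. This proves Theorem 1(b). ∎
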